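\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}\newcommand{\sR}{\mathcal R}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\bU}{\mathbf U}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\CH}{{\rm CH}}\newcommand{\cyc}{{\rm cyc}}
\newcommand{\Ker}{{\rm Ker}}\newcommand{\Spec}{{\rm Spec}\,}
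\newcommand{\divf}{{\rm div}}\newcommand{\cl}{{\rm cl}}
\newcommand{\Res}{{\rm Res}}\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Fitt}{{\rm Fitt}}\newcommand{\sing}{{\rm sing}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}

\begin{document}
\title{Bloch's formula with modulus on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove Bloch's formula for 0-cycles with modulus on normal projective
varieties whose reflexive differential forms extend. It holds for every
modulus in characteristic zero and for every large modulus in positive
characteristic, where largeness cannot be dropped. The extension property is
also necessary, if the formula is to hold after extending the base field.
Over number fields, no condition on the singularities is needed.
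\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a normal, geometrically integral projective variety of dimension
$d\ge 2$ over a perfect field $k$. By a \emph{modulus} on $X$ we shall mean
an effective Cartier divisor $D$ whose complement $U$ is smooth. The
Kato-Saito idele class group is
$C_{KS}(X,D)=H^d_{\rm nis}(X,\sK^M_{d,(X,D)})$. It receives a cycle class map
\[
\cyc_{X|D}\colon \sZ_0(U)\to C_{KS}(X,D),
\]
which is surjective by \cite[Theorem~2.5]{KS}. We shall say that
\emph{Bloch's formula holds for $(X,D)$} if this map induces an isomorphism
$\CH_0(X|D)\cong C_{KS}(X,D)$, where $\CH_0(X|D)$ is the Chow group with
modulus of Kerz and Saito \cite{KeS}.

Suppose first that $X$ is smooth. Gupta and Krishna \cite[Theorem~1.1]{GK}
proved the formula when $k$ is a finite field or its algebraic closure. It is
also known for surfaces \cite{BKS}, and for integral $D$ over algebraically
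closed fields \cite{GK20}. When $D_{\rm red}$ has simple normal crossings, it
follows by combining two later papers of R\"ulling and Saito
\cite{RS-cyc}, \cite{RS-1}.

For singular $X$ over a finite field, \cite[Theorem~1.2]{GK} gives an
isomorphism of pro-groups indexed by the multiples of $D$. The case of an
individual modulus is left open there (see \cite[\S~9.3]{GK}). We shall see
that it is governed by the differential forms on $X$.

\subsection{Bloch's formula in positive characteristic}
Let $\Omega^{[j]}_X$ be the reflexive hull of $\Omega^j_{X/k}$. We say that
\emph{$j$-forms on $X$ extend} if every section of $\Omega^{[j]}_X$ over an
open set $W$ is regular at the generic point of every prime divisor on every
normal variety proper and birational over $W$. If there is a resolution
$\pi\colon\wt X\to X$, this means that $\pi_*\Omega^j_{\wt X}=\Omega^{[j]}_X$,
but we do not assume that a resolution exists. A statement holds \emph{for
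all large $D$} if it holds for all moduli which dominate some fixed modulus.

\begin{thm}\label{thm:p}
Assume that $k$ has characteristic $p>0$ and let $r\ge 0$.
\begin{enumerate}
\item Suppose that $j$-forms on $X$ extend for all $j\le r+1$. Then there is
a modulus $D_1$ such that Bloch's formula holds for $(X_L,D_L)$ for every
modulus $D\ge D_1$ and every finitely generated extension $L/k$ of
transcendence degree at most $r$. If $X$ is smooth, one can take $D_1=0$.
\item Let $L=k(T_1,\dots,T_r)$. If Bloch's formula holds for $(X_L,D_L)$ for
all large $D$, then $j$-forms on $X$ extend for all $j\le r$.
\end{enumerate}
In particular, the formula holds for all large $D$ over every finitely
generated extension of $k$ if and only if forms of all degrees on $X$ extend.
\end{thm}

Over $k$ itself, only 1-forms are involved. For a local complete intersection
which is smooth in codimension two, $\Omega^1_{X/k}$ has projective dimension
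at most one and is therefore reflexive. This gives the following.

\begin{cor}
If $k$ has positive characteristic and $X$ is a local complete intersection
which is smooth in codimension two, then Bloch's formula holds for $(X,D)$
for all large $D$.
\end{cor}

It is natural to hope that Theorem~\ref{thm:p}(1) holds for every modulus, or
that over a finite field it needs no hypothesis on forms. Both statements are
false.

\begin{thm}\label{thm:ex}
Let $k$ be a finite field of characteristic $p$.
\begin{enumerate}
\item The toric surface $X=\P(1,1,p)$ has a modulus $D$ such that Bloch's
formula fails for $(X,nD)$ for every $n\ge1$.
\item Let $p\ge 3$ and let $X$ be the quotient of $(\P^1)^p$ by the cyclic
permutations of the factors. Then forms of all degrees on $X$ extend, but
Bloch's formula fails for some modulus.
\end{enumerate}
\end{thm}

\subsection{Bloch's formula in characteristic zero}
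In characteristic zero we can treat every modulus, and only the sheaf
$\omega_X=\Omega^{[d]}_X$ matters.

\begin{thm}\label{thm:0}
Assume that $k$ has transcendence degree $t\le\infty$ over $\Q$. Let
$\pi\colon\wt X\to X$ be a resolution of singularities.
\begin{enumerate}
\item If $\pi_*\omega_{\wt X}=\omega_X$ at all points of codimension at most
$t+1$, then Bloch's formula holds for $(X,D)$ for every modulus $D$.
\item If $t=\infty$ and Bloch's formula holds for all large $D$, then
$\pi_*\omega_{\wt X}=\omega_X$.
\item For no finite $t\ge1$ can the bound $t+1$ in (1) be lowered to $t$.
\end{enumerate}
\end{thm}

The hypothesis of (1) is empty for $t=0$. Moreover, $X$ has rational
singularities exactly when it is Cohen-Macaulay and
$\pi_*\omega_{\wt X}=\omega_X$. We thus get the following.

\begin{cor}
Bloch's formula holds for every modulus if $k$ is algebraic over $\Q$, or if
$k$ has characteristic zero and $X$ has rational singularities. Conversely,
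if $k=\C$, $X$ is Cohen-Macaulay and the formula holds for every modulus,
then $X$ has rational singularities.
\end{cor}

By a theorem of Kebekus and Schnell \cite{KeSc}, which we shall not use, the
equality $\pi_*\omega_{\wt X}=\omega_X$ implies in characteristic zero that
forms of all degrees extend. So the criteria in Theorems~\ref{thm:p}
and~\ref{thm:0} agree.

The converse statements have a precursor in \cite{RS-1}. R\"ulling and Saito
show there that a normal Cohen-Macaulay variety in characteristic zero has
rational singularities if and only if the modulus of a top form can be tested
in codimension one. Our proof of the converses uses the same idea. The main
new assertions are those which say that the formula does hold.

Our criteria are exact only over sufficiently large fields. In particular, we
do not know a necessary and sufficient condition over a fixed finite field.

\subsection{A comparison for all normal varieties}
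The proofs start from the following bound on the failure of Bloch's formula.
Let $J=\Fitt_d(\Omega^1_{X/k})$ be the Jacobian ideal of $X$.

\begin{thm}\label{thm:Jac}
Let $D$ be a modulus and $c\ge0$ an integer with $\sI_D^c\subset J$. Then the
identity of $\sZ_0(U)$ induces, for every $n\ge1$, surjections
\[
\CH_0(X|(n+c)D)\surj C_{KS}(X,nD)\surj \CH_0(X|nD).
\]
\end{thm}

One can take $c=0$ if $X$ is smooth. This step alone therefore extends
\cite[Theorems~1.1, 1.2]{GK} to all perfect fields.

\subsection{Application to fundamental groups with modulus}
For $k$ finite, two quotients $\pi_1^{\rm adiv}(X,D)$ and
$\pi_1^{\rm ab}(X,D)$ of $\pi_1^{\rm ab}(U)$ are studied in \cite{GK}. They
bound the ramification at the generic points of $D$ and along curves,
respectively. The next result extends \cite[Theorem~1.4]{GK} to singular
varieties.

\begin{cor}\label{cor:pi}
If $k$ is finite and 1-forms on $X$ extend, then
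$\pi_1^{\rm adiv}(X,D)=\pi_1^{\rm ab}(X,D)$ for all large $D$.
\end{cor}

\subsection{An overview of proofs}
The reciprocity pairing of \cite{RS-1} provides a map
$C_{KS}(X,D)\to\CH_0(X|D)$. It remains to decide whether $\cyc_{X|D}$ kills
the rational equivalences. In \S~\ref{sec:sym}, we express their classes
through local symbols attached to branches of curves. In \S~\ref{sec:Jac}, we
make a branch regular inside a finite flat cover of a neighborhood in $X$.
This gives an explicit representative of the local symbol and proves
Theorem~\ref{thm:Jac}.

In \S~\ref{sec:p}, we show that for a large modulus, the local symbol is the
exponential of a class in coherent local cohomology. That class vanishes by
duality when forms extend. The truncated exponential is borrowed from Kato's
theory of the refined Swan conductor \cite{Kato89}.

In \S~\ref{sec:0}, we compare $X$ with a resolution by means of a local
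vanishing theorem. Number fields are special here because they have no
absolute differentials, a fact exploited for normal surfaces by Krishna and
Srinivas \cite{KrSr}. The negative results are proven in \S~\ref{sec:fail},
where forms detect 0-cycles as in Mumford's method \cite{Mumford}.

\subsection{Notation}
We keep $k$, $X$ and $d$ as above. Differential forms are relative to $k$
unless we say otherwise. For an integral curve $C\not\subset D$, we write
$\nu\colon C_n\to X$ for the map from its normalization. We have
$\CH_0(X|D)=\sZ_0(U)/\sR_0(X|D)$, where $\sR_0(X|D)$ is generated by the
cycles $\nu_*\divf(g)$ with $g\in k(C)^\times$ and $g\equiv1$ modulo $\nu^*D$.

Sheaves and cohomology refer to the Nisnevich topology. If the stalks of a
sheaf vanish over all points of dimension greater than $e$, then its
cohomology vanishes in degrees greater than $e$ \cite[(1.2.5)]{KS}. We shall
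use this without comment.

\section{Local symbols}\label{sec:sym}
In this section, we reduce Bloch's formula to a local statement. In
\S~\ref{sec:sym}--\ref{sec:p}, we let $L/k$ be finitely generated of
transcendence degree $r$ and put $Y=X_L$. We fix a modulus $D$ on $X$, and
write $D$ and $U$ also for their base changes to $L$.

\subsection{Relative Milnor $K$-theory}\label{sec:K}
Let $O$ be the Henselian local ring of a smooth variety of dimension $d$ at a
point of codimension one. Let $\fm=(z)$ be its maximal ideal, $v$ its
valuation, $F$ its fraction field and $\kappa$ its residue field, which is
infinite. For $I\subset\fm$, put $K^M_d(O,I)=\Ker(K^M_d(O)\to K^M_d(O/I))$.
For $m\ge1$, let $\bU^m\subset K^M_d(F)$ be generated by
$\{1+\fm^m,F^\times,\dots,F^\times\}$. We shall use the following facts.

\begin{enumerate}
\item[(K1)] $K^M_d(O)$ is the kernel of the tame symbol on $K^M_d(F)$
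\cite[Proposition~10]{Kerz10}. The group $K^M_d(O,I)$ is generated by
$\{1+I,O^\times,\dots,O^\times\}$ \cite[Lemma~1.3.1]{KS}.
\item[(K2)] If $O'/O$ is finite and unramified, the norm $N$ takes
$K^M_d(O',IO')$ into $K^M_d(O,I)$. Indeed, it comes from a transfer for local
rings which commutes with base change \cite[\S~5]{Kerz09}.
\item[(K3)] One has $\bU^{m+1}\subset K^M_d(O,\fm^m)\subset\bU^m$. In
characteristic zero, the second inclusion is an equality, and there is a
surjection $\Omega^{d-1}_{\kappa/\Q}\to\bU^m/\bU^{m+1}$ which sends
$\bar a\dlog\bar u_2\cdots\dlog\bar u_d$ to $\{1+z^ma,u_2,\dots,u_d\}$
(\cite[\S~4]{BK}, \cite[Lemma~2.4]{RS-cyc}).
\end{enumerate}

Let $\sF_D$ be the sheaf whose sections over a connected \'etale $Y$-scheme
$W$ are the elements of $K^M_d(k(W))$ which, at every point $w$ of
codimension one, are unramified and lie in $K^M_d(\sO^h_{W,w},\sI_D)$ if $w$
is over $D$. The map $\sK^M_{d,(Y,D)}\to\sF_D$ is an isomorphism in
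codimension at most one. Hence
\[
C_{KS}(Y,D)=H^d(Y,\sF_D).
\]
On $U$, the sheaf $\sF_D$ has the Gersten resolution \cite{Rost}. We shall
write $\sF_h$ for the sheaf attached in the same way to a divisor with
equation $h$.

\subsection{The R\"ulling-Saito pairing}
One half of Bloch's formula holds without any hypothesis.

\begin{prop}\label{prop:RS}
One has $\Ker(\cyc_{Y|D})\subset\sR_0(Y|D)$. Hence Bloch's formula holds for
$(Y,D)$ if and only if $\cyc_{Y|D}$ kills $\sR_0(Y|D)$.
\end{prop}
\begin{proof}
Let $G$ be a reciprocity sheaf over $k$ and let $a\in G(X\setminus D)$ have
modulus $(X,D)$. Regard a cycle $\zeta\in\sZ_0(U)$ as a finite correspondence
from $\Spec L$ to $X\setminus D$. By \cite[Lemma~6.6, Proposition~6.7]{RS-1}
(see also \cite[\S~2]{RS-2}), the map $\zeta\mapsto\zeta^*a\in G(L)$ factors
through $C_{KS}(Y,D)$. This result does not require $X$ to be smooth.

Take $G=h_0(X,D)_{\rm nis}$. It is a reciprocity sheaf by
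\cite[Theorem~2.3.3]{KSY} and \cite[Theorem~0.1]{Saito}, and
$G(L)=\CH_0(Y|D)$ by \cite[Theorem~3.2.1]{KSY}. The class $a$ of the identity
of $X\setminus D$ has modulus $(X,D)$ by definition, and $\zeta^*a$ is the
class of $\zeta$.
\end{proof}

\subsection{Branches}\label{sec:br}
Let $x\in D$ be a closed point of $Y$. Put $R=\sO^h_{Y,x}$ and $S=\Spec R$,
and let $f\in R$ be an equation of $D$. A \emph{branch} at $x$ is a prime
$\fp\subset R$ with $\dim R/\fp=1$ and $f\notin\fp$. We denote the
normalization of $R/\fp$ by $V$. It is a discrete valuation ring which is
finite over $R$.

For a sheaf $\sA$ on $S$, there is a boundary map
$\partial_\fp\colon H^{d-1}_\fp(\sA)\to H^d_x(\sA)$. For $\sA=\sF_D$, we get
the \emph{local symbol}
\[
\partial_\fp\colon k(\fp)^\times\to H^d_x(\sF_D).
\]
If $C\not\subset D$ is an integral curve, the points $P\in C_n$ over $D$
correspond to the branches $\fp(P)$ which lie on $C$, with $V=\sO^h_{C_n,P}$.
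The coniveau spectral sequence shows that, for $g\in k(C)^\times$ invertible
at these points,
\begin{equation}\label{eq:rec}
\cyc_{Y|D}(\nu_*\divf(g))=\pm\sum_{P\in\nu^{-1}(D)}\partial_{\fp(P)}(g)
\quad\text{in } C_{KS}(Y,D).
\end{equation}
Bloch's formula thus holds if $\partial_\fp(1+fV)=0$ for all branches. We
shall compute the local symbols as follows.

\begin{lem}\label{lem:bd}
Let $\sA\subset\sB$ be sheaves on $S$ which agree where $f\neq0$. Let
$Z\subset S$ be the closure of a finite set of branches. Let
$\beta\in H^{d-1}_Z(\sB)$ have restrictions
$\beta_\fp\in H^{d-1}_\fp(\sB)=H^{d-1}_\fp(\sA)$ to these branches, and image
$\bar\beta\in H^{d-1}_Z(\sB/\sA)=H^{d-1}_x(\sB/\sA)$. Then the connecting map
sends $\bar\beta$ to $\pm\sum_\fp\partial_\fp(\beta_\fp)\in H^d_x(\sA)$.
\end{lem}
\begin{proof}
Take the Godement resolutions $A^\bullet\subset B^\bullet$ and represent
$\beta$ by a cocycle $b\in\Gamma_Z(B^{d-1})$. Away from $x$, it is a section
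of $A^{d-1}$. Extend this section to $a\in\Gamma_Z(A^{d-1})$. Then $da$
represents $\sum\partial_\fp(\beta_\fp)$. On the other hand,
$b-a\in\Gamma_x(B^{d-1})$ lifts a representative of $\bar\beta$, and
$d(b-a)=-da$.
\end{proof}

\subsection{Residues}
The sheaf $\omega_Y:=\omega_X\otimes_k\Omega^r_L$ is the reflexive hull of
$\Omega^{d+r}_{Y/k}$ and is a canonical sheaf of $Y$. Duality gives a trace
$H^d(Y,\omega_Y)\to\Omega^r_L$, and hence a map
$\Res_x\colon H^d_x(\omega_Y)\to\Omega^r_L$.

For a branch $\fp$, let $\cl(\fp)\in H^{d-1}_\fp(\Omega^{d-1}_{Y/k})$ be the
image under $\dlog$ of the generator of $H^{d-1}_\fp(\sK^M_{d-1})=\Z$. It is
the \v{C}ech class of $\dlog y_1\cdots\dlog y_{d-1}$, where the $y_i$ are
regular parameters of $R_\fp$. Since the $y_i$ and $dy_i$ kill it, the
product $\beta\wedge\cl(\fp)$ is defined for a form $\beta$ on $k(\fp)$. The
transitivity of traces for $C_n\to Y\to\Spec L$ \cite[Chapter~VI]{RD} gives
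\begin{equation}\label{eq:res}
\Res_x\,\partial_\fp(\beta\wedge\cl(\fp))=\pm\Res_V(\beta)
\quad\text{for }\beta\in\Omega^{r+1}_{k(\fp)}.
\end{equation}
Here $\Res_V$ is the residue map of the regular curve $C_n$ at the point
defined by $\fp$. It vanishes on $\Omega^{r+1}_V$. It is the classical
residue when the residue field of $V$ is separable over $L$.

\section{The Jacobian bound}\label{sec:Jac}
Our aim here is to represent local symbols by cohomology classes with support
and to deduce Theorem~\ref{thm:Jac}. We fix $x$, $f$ and $\fp$ as in
\S~\ref{sec:br}.

\subsection{A finite cover adapted to a branch}
The next lemma makes the branch regular on a finite cover of $S$, and cuts it
out by $d-1$ equations up to an error measured by $J$.

\begin{lem}\label{lem:cover}
There are a local $R$-algebra $R'$, a surjection of $R$-algebras $R'\to V$
with kernel $\fq$, and elements $y_1,\dots,y_{d-1}\in\fq$ and $\Delta\in R'$
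with the following properties.
\begin{enumerate}
\item The map $\phi\colon S'=\Spec R'\to S$ is a finite flat local complete
intersection morphism. It is \'etale over the generic points of $\{f=0\}$.
\item $Z=\Spec R'/(y_1,\dots,y_{d-1})$ has dimension one. At each of its
generic points, $f$ is invertible and $\phi$ is \'etale.
\item $\Delta\fq\subset(y_1,\dots,y_{d-1})$ and $\Delta V=JV$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a surjection $P=R[T_1,\dots,T_n]\to V$ with $n\ge1$, and let $Q$ be its
kernel. Since $k$ is perfect, $V$ is formally smooth over $k$. So the sequence
\[
0\to Q/Q^2\to\Omega^1_P\otimes V\to\Omega^1_V\to0
\]
is split exact and $\Omega^1_V$ is free. The middle term is the sum of
$\Omega^1_X\otimes V$ and a free module. Hence the torsion submodule $M$ of
$Q/Q^2$ satisfies $\Fitt_0(M)=JV$.

The rank of $Q/Q^2$ is $n+d-1$, because $P_Q$ is regular of that dimension.
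Choose $s_1,\dots,s_{n+d-1}\in Q$ which give a basis of $(Q/Q^2)/M$. As
$\Omega^1_{V/R}$ is torsion, we can number them so that
$\det(\partial s_i/\partial T_j)_{i,j\le n}\notin Q$. Both properties persist
if we change the $s_i$ by elements of $Q^2$. We shall make three such changes.

First, $Q$ contains a monic polynomial in each $T_i$. Adding high powers of
these, we can assume for $i\le n$ that $s_i=T_i^m+(\text{terms of total
degree}<m)$, with $m$ independent of $i$. Then $P/(s_1,\dots,s_n)$ is a
finite free complete intersection over $R$.

Next, the generic points $\eta$ of $\{f=0\}$ have height one and differ from
$\fp$. So some $w\in\fp$ lies in none of them. Replace $s_i$ by $s_i+w^2g_i$
for $i\le n$, where $\deg g_i<m$. If the coefficients of the $g_i$ range over
$k(\eta)$, we obtain every system over $k(\eta)$ with leading terms $T_i^m$.
The \'etale systems form a non-empty open set among them. The image of $R$ in
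$\prod_\eta R/\eta$ contains a product of non-zero ideals, and these are
infinite sets. We can thus choose $g_i\in P$ so that the fibers over all
$\eta$ are \'etale.

Let $R'$ be the local factor of $P/(s_1,\dots,s_n)$ which maps onto $V$. Then
(1) holds, and $\phi$ is \'etale at $\fq$. Let $B\subset S'$ be the union of
$\{f=0\}$ and the non-\'etale locus. Then $\dim B\le d-1$ and $\fq\notin B$.
So no point of $B$ other than the closed point contains $\fq^2$. By prime
avoidance for cosets \cite[Theorem~124]{Kap}, we can choose successively
$y_i\in s_{n+i}+\fq^2$ such that
\[
\dim(B\cap\{y_1=\dots=y_i=0\})\le d-1-i.
\]
Then $Z\cap B$ is the closed point. This gives (2), since $\{f=0\}\subset B$.

Finally, let $M'=\fq/(y_1,\dots,y_{d-1})$. Then $M'\otimes_{R'}V\cong M$. The
ideal $\Fitt_0(M')$ annihilates $M'$ and maps onto $\Fitt_0(M)=JV$. We take
for $\Delta$ an element of this ideal which maps to a generator of $JV$.
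\end{proof}

\subsection{Two classes with support}\label{sec:cls}
The cup product of the divisor classes of the $y_i$ is an element of
$H^{d-1}_Z(S',\sK^M_{d-1})$. As $\phi_*$ is exact, it defines a class
\[
\theta\in H^{d-1}_{\phi(Z)}(S,\phi_*\sK^M_{d-1}).
\]
Let $\sM$ be the quotient of $\Omega^{d-1}_{Y/k}$ by its torsion. Let $h\in R$
be a non-unit which divides $f$, and let $b\in hJV$. Choose a lift
$\wt b\in h\Delta R'$ of $b$ and define
\begin{align*}
\mu&\colon\phi_*\sK^M_{d-1}\to\sF_h, &
\mu(\sigma)&=N(\{1+\wt b\}\cdot\sigma),\\
\lambda&\colon\phi_*\sK^M_{d-1}\to h\sM, &
\lambda(\sigma)&=\Tr(\wt b\dlog\sigma).
\end{align*}
Here $N$ is the norm at the generic points of the reduced scheme $S'$. It
preserves unramified elements because norms commute with tame symbols. So
$\mu$ takes values in $\sF_h$ by (K2) and Lemma~\ref{lem:cover}(1). The map
$\Tr$ is the trace on K\"ahler forms for a finite flat local complete
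intersection \cite[\S~16]{Kunz}.

\begin{lem}\label{lem:cls}
The classes $\mu(\theta)$ and $\lambda(\theta)$ restrict at $\fp$ to
$(1+b)^{\pm1}$ and $\pm b\,\cl(\fp)$, respectively. They vanish at the other
generic points of $\phi(Z)$.
\end{lem}
\begin{proof}
The restriction to a generic point of $\phi(Z)$ is a sum over the generic
points $z$ of $Z$ above it. The scheme $S'$ is regular at $z$, and the cup
product gives an integer $m_z\in H^{d-1}_z(\sK^M_{d-1})=\Z$. The
contributions of $z$ are the norm of $(1+\wt b(z))^{\pm m_z}$ and the trace of
$m_z\wt b(z)\cl(z)$.

If $z\ne\fq$, then $\Delta(z)=0$ by Lemma~\ref{lem:cover}(3), so both
contributions vanish. Since $\Delta\notin\fq$, the $y_i$ generate
$\fq R'_\fq$ and $m_\fq=\pm1$. Moreover, $\phi$ is \'etale at $\fq$ and
$k(\fq)=k(\fp)$. So $\phi$ identifies the Henselizations at $\fq$ and $\fp$,
and the lemma follows.
\end{proof}

\begin{prop}\label{prop:Jac}
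The local symbol $\partial_\fp$ kills $1+fJV$.
\end{prop}
\begin{proof}
Take $h=f$. Apply Lemma~\ref{lem:bd} to $\sA=\sB=\sF_f$ and
$\beta=\mu(\theta)$, and use Lemma~\ref{lem:cls}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Jac}}
We apply \eqref{eq:rec} and Propositions~\ref{prop:Jac} and~\ref{prop:RS} to
the modulus $nD$, with $L=k$. They give
\[
\sR_0(X|(n+c)D)\subset\Ker(\cyc_{X|nD})\subset\sR_0(X|nD).
\]
The theorem follows because $\cyc_{X|nD}$ is surjective. \qed

\section{The case of positive characteristic}\label{sec:p}
In this section, $k$ has characteristic $p>0$, so that forms over $k$ are the
same as absolute forms. We shall remove the factor $J$ from
Proposition~\ref{prop:Jac} and prove Theorem~\ref{thm:p}(1).

\subsection{Vanishing of the additive symbol}
We first show that a form which extends has no pole on any curve.

\begin{lem}\label{lem:Neron}
Assume that $j$-forms on $X$ extend. Let $W\subset X$ be open and
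$\omega\in\Omega^{[j]}_X(W)$. Let $A$ be a discrete valuation ring essentially
of finite type over $k$, and let $\gamma\colon\Spec A\to W$ be a $k$-morphism
which sends the generic point into the smooth locus. Then
$\gamma^*\omega\in\Omega^j_A$.
\end{lem}
\begin{proof}
We can assume $W=\Spec B$. Choose $g\in B$ such that $B[1/g]$ is smooth and
$\gamma^*g\ne0$. The $A$-scheme
\[
\Spec\,(B\otimes_kA)[z]/(zg-\gamma^*g)
\]
has smooth generic fiber, and it has a section given by $\gamma$ and $z=1$. By
N\'eron's smoothening theorem \cite[\S~3.1, Theorem~3]{BLR}, the section
factors through a smooth $A$-scheme $W'$ with the same generic fiber. Then
$W'$ is essentially smooth over $k$ and $W'\to W$ is dominant.

Let $w\in W'$ have codimension one. By Abhyankar's inequality, its valuation
restricts on $k(X)$ either to the trivial valuation or to that of a prime
divisor over $W$. In both cases, the pull-back of $\omega$ is regular at $w$.
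It is therefore regular on $W'$, and we restrict it to the section.
\end{proof}

\begin{lem}\label{lem:add}
Assume that $j$-forms on $X$ extend for $j\le r+1$. Then
$\partial_\fp(b\,\cl(\fp))=0$ in $H^d_x(\sM)$ for every branch $\fp$ at $x$ and
every $b\in V$.
\end{lem}
\begin{proof}
By local duality, a class $\xi\in H^d_x(\sM)$ is zero if $\Res_x(s(\xi))=0$ for
every $s\in\mathcal Hom(\sM,\omega_Y)_x$. The wedge product gives an
isomorphism of reflexive sheaves
\[
\mathcal Hom(\sM,\omega_Y)\cong
\bigoplus_{j\le r+1}\Omega^{[j]}_X\otimes_k\Omega^{r+1-j}_L .
\]
By Lemma~\ref{lem:Neron}, a germ $\omega$ of this sheaf at $x$ restricts to an
element of $\Omega^{r+1}_V$. Hence $\Res_V(b\omega)=0$, and we conclude by
\eqref{eq:res}.
\end{proof}

\subsection{The truncated exponential}
We now pass from forms to symbols.

\begin{lem}\label{lem:exp}
Let $O$ be as in \S~\ref{sec:K}, and let $h,f\in\fm$ be non-zero with
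$v(h)\le v(f)<2v(h)$. Then there is a homomorphism
\[
\exp\colon h\Omega^{d-1}_O/f\Omega^{d-1}_O\to K^M_d(O,hO)/K^M_d(O,fO)
\]
which sends $a\dlog u_2\cdots\dlog u_d$ to $\{1+a,u_2,\dots,u_d\}$ for
$a\in hO$ and $u_i\in O^\times$. For a finite unramified extension $O'/O$, one
has $N\circ\exp=\exp\circ\Tr$.
\end{lem}
\begin{proof}
The formula is additive in $a$ because $h^2\in fO$. By \cite[Lemma~4.2]{BK},
$\Omega^{d-1}_O$ is the quotient of $O\otimes(O^\times)^{\otimes(d-1)}$ by two
kinds of relations.

The first kind kills the tensors with a repeated unit. We have
$\{1+a,u,u\}=\{1+a,-1,u\}$. This is zero if $p=2$, and is congruent to
$2\{1+a/2,-1,u\}=0$ otherwise.

The second kind identifies $\sum u_i\otimes u_i\otimes\sigma$ with
$\sum u'_j\otimes u'_j\otimes\sigma$, where the $u_i,u'_j$ are units with
$\sum u_i=\sum u'_j$. Since $\{1+hu,u\}=-\{1+hu,-h\}$, the difference of the
two images is
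\[
\Big\{\frac{\prod(1+hu'_j)}{\prod(1+hu_i)},-h\Big\}\cdot\sigma
\in\bU^{2v(h)}.
\]
It lies in $K^M_d(O,fO)$ by (K3). So $\exp$ is defined on $h\Omega^{d-1}_O$,
and it clearly kills $f\Omega^{d-1}_O$.

As $\Omega^{d-1}_{O'}=O'\otimes_O\Omega^{d-1}_O$, it suffices to check the
last assertion for $a\in hO'$ and $u_i\in O^\times$. It then follows from the
projection formula and the congruence $N(1+a)\equiv1+\Tr(a)$ modulo $h^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:p}(1)}
Fix a modulus $D_0$, with $D_0=0$ if $X$ is smooth. Let $\omega_X^\bullet$ be
the normalized dualizing complex. The coherent sheaves
$\mathcal Ext^{1-d}(\Omega^j_X/{\rm torsion},\omega_X^\bullet)$ are supported
on $X_\sing$. Choose $c\ge1$ such that $\sI_{D_0}^c$ annihilates all of them
and is contained in $J$. The sheaf $\sM$ is a direct sum of base changes of
the sheaves $\Omega^j_X/{\rm torsion}$. So local duality gives
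\begin{equation}\label{eq:ann}
\sI_{D_0}^c\,H^{d-1}_x(\sM)=0
\end{equation}
for every $L$ and every closed point $x\in Y$. We put $D_1=(4c+1)D_0$.

Let $D\ge D_1$. By Proposition~\ref{prop:RS} and \eqref{eq:rec}, it suffices
to show that $\partial_\fp(1+b)=0$ for every branch $\fp$ at a point $x\in D$
and every $b\in fV$. Let $f_0\in R$ be an equation of $D_0$, and put
\[
h=ff_0^{-c},\qquad h'=ff_0^{-2c}.
\]
Then $b\in hJV$, so we have the maps $\mu$ and $\lambda$ of \S~\ref{sec:cls}.

By Lemmas~\ref{lem:bd} and~\ref{lem:cls}, the image of $\lambda(\theta)$ in
$H^{d-1}_x(h\sM/f\sM)$ has boundary
$\pm\partial_\fp(b\,\cl(\fp))\in H^d_x(f\sM)$. This is zero by
Lemma~\ref{lem:add}, applied to $b/f$. That image therefore comes from
$H^{d-1}_x(h\sM)$. The map $H^{d-1}_x(h\sM)\to H^{d-1}_x(h'\sM)$ is zero by
\eqref{eq:ann}. We conclude that
\begin{equation}\label{eq:van}
\lambda(\theta)\ \text{ maps to zero in }\ H^{d-1}_x(h'\sM/f\sM).
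\end{equation}

At the generic points of $\{f_0=0\}$, we have $v(f)<2v(h')$ because $D\ge D_1$.
A section of $\sF_{h'}/\sF_f$ is determined by its germs over these points.
Along $\{f_0=0\}$, a section of $h'\sM$ is locally a sum of forms
$a\dlog u_2\cdots\dlog u_d$ with $a\in h'\sO$ and $u_i\in\sO^\times$, and the
corresponding symbols are sections of $\sF_{h'}$. Lemma~\ref{lem:exp} thus
gives a map of sheaves
\[
\exp\colon h'\sM/f\sM\to\sF_{h'}/\sF_f .
\]
Since $\phi$ is \'etale over the generic points of $\{f_0=0\}$, the last part
of that lemma shows that $\mu=\exp\circ\lambda$ as maps to $\sF_{h'}/\sF_f$.

By \eqref{eq:van}, $\mu(\theta)$ now maps to zero in
$H^{d-1}_x(\sF_{h'}/\sF_f)$. Lemmas~\ref{lem:bd} and~\ref{lem:cls}, applied to
$\sF_f\subset\sF_{h'}$, yield $\partial_\fp(1+b)=0$. \qed

\medskip
{\bf Proof of Corollary~\ref{cor:pi}.}
Restrict a character $\chi$ of $\pi_1^{\rm ab}(U)$ to $\sZ_0(U)$ by means of
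the Frobenius elements, which generate a dense subgroup. By
\cite[Theorem~1.3]{GK}, $\pi_1^{\rm adiv}(X,D)$ is the profinite completion of
$C_{KS}(X,D)$. So $\chi$ factors through it if and only if $\chi$ kills
$\Ker(\cyc_{X|D})$. By the class field theory of curves, $\chi$ factors
through $\pi_1^{\rm ab}(X,D)$ if and only if it kills $\sR_0(X|D)$. These two
subgroups agree for large $D$ by Theorem~\ref{thm:p}(1). \qed

\section{The case of characteristic zero}\label{sec:0}
We shall now prove Theorem~\ref{thm:0}(1). Its hypothesis does not depend on
the resolution. Given a modulus $D$, we choose $\pi\colon\wt X\to X$ to be
projective and an isomorphism over $U$, such that the support $E$ of
$\wt D=\pi^*D$ has simple normal crossings. We fix $N\ge2$ with
$\sI_D^{N-1}\subset J$ and put
\[
\sC=\sF_{\wt D}/\sF_{N\wt D},\qquad
\sQ^\bullet=\Omega^\bullet_{\wt X/\Q}(\log E)\otimes
\big(\sO(-\wt D)/\sO(-N\wt D)\big).
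\]

\subsection{The sheaf $\sC$ and its direct images}
We first describe $\sC$ by differential forms.

\begin{lem}\label{lem:dlog}
The de Rham complex $\sQ^\bullet$ is acyclic, and so is its analogue relative
to $k$. The map $\dlog$ induces an isomorphism
$\sC\cong\Ker(\sQ^d\to\sQ^{d+1})$.
\end{lem}
\begin{proof}
Either complex has a finite filtration with quotients of the form
$\Omega^\bullet(\log E)(-A)|_{E_i}$, where $A\ge\wt D$ is supported on $E$ and
$E_i$ is a component of $E$. Choose local coordinates adapted to $E$, with
$E_i=\{z=0\}$, and let $\iota$ be the contraction with $z\,\partial/\partial z$.
On this quotient, $d\iota+\iota d$ is multiplication by the multiplicity of
$E_i$ in $A$. That multiplicity is non-zero, and the acyclicity follows.

The map $\dlog$ takes $\sF_{n\wt D}$ to closed forms in the locally free sheaf
$\Omega^d_{\wt X/\Q}(\log E)(-n\wt D)$, as one checks in codimension one by
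(K1). Its injectivity on $\sC$ can be checked at the generic points of $E$.
There we use (K3). The composite
\[
\Omega^{d-1}_{\kappa/\Q}\surj\bU^m/\bU^{m+1}\xrightarrow{\dlog}
\frac{z^m\Omega^d_{O/\Q}(\log)}{z^{m+1}\Omega^d_{O/\Q}(\log)}
\to\Omega^{d-1}_{\kappa/\Q},
\]
whose last arrow divides by $z^m$ and takes the residue, is multiplication by
$\pm m$. So $\dlog$ is injective on each graded piece.

By acyclicity, $\Ker(\sQ^d\to\sQ^{d+1})$ is locally generated by the forms
$da\wedge\dlog u_2\cdots\dlog u_d$, where $a\in\sO(-\wt D)$ and the $u_i$ are
invertible away from $E$. Such a form is the image of
$\{\sum_{i<N}a^i/i!,u_2,\dots,u_d\}$. Near $E$, this symbol is a section of
$\sF_{\wt D}$ by (K3).
\end{proof}

We shall use the following vanishing theorem \cite[Theorem~32.1]{MP}. It
holds for any variety $X$ with an effective Cartier divisor whose complement
is smooth, and any log resolution $\pi$ as above:
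\begin{equation}\label{eq:AN}
R^q\pi_*\Omega^a_{\wt X/k}(\log E)=0\quad\text{for }a+q>\dim X.
\end{equation}
It is stated over $\C$ and extends to all fields of characteristic zero by
flat base change.

\begin{prop}\label{prop:van}
Assume the hypothesis of Theorem~\ref{thm:0}(1) and let $q\ge1$. Then the
stalks of $R^q\pi_*\sC$ vanish over every point $y\in X$ of codimension
$c\le q+1$.
\end{prop}
\begin{proof}
We can assume $c\ge2$, since $\pi$ is an isomorphism in codimension one.
Choose functions $w_1,\dots,w_{d-c}$ near $y$ which give a transcendence basis
of $k(y)/k$, and put $k'=k(w_1,\dots,w_{d-c})$. We restrict everything to the
generic fiber of the map to $\A^{d-c}$ which they define. This fiber is a
normal $k'$-variety of dimension $c$ with $y$ as a closed point, and $\pi$
restricts to a log resolution of it.

Let $\ov\sQ^\bullet$ be the analogue of $\sQ^\bullet$ relative to $k'$, and
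let $\ov\sC^a=\Ker(\ov\sQ^a\to\ov\sQ^{a+1})$. The forms coming from $k'$
define a filtration of $\sQ^\bullet$, finite in each degree, with quotients
$\Omega^b_{k'/\Q}\otimes_{k'}\ov\sQ^{\bullet-b}$. These quotients are acyclic
by the proof of Lemma~\ref{lem:dlog}. Hence $\sC$ has a finite filtration with
quotients
\[
\Omega^{d-a}_{k'/\Q}\otimes_{k'}\ov\sC^a,\qquad 1\le a\le d,
\]
where we have used that $\ov\sC^0=0$.

By \eqref{eq:AN} over $k'$ and the projection formula, $R^i\pi_*\ov\sQ^a=0$ for
$i+a>c$. The resolution $\ov\sC^a\to\ov\sQ^a\to\ov\sQ^{a+1}\to\cdots$ then
shows that $R^q\pi_*\ov\sC^a=0$ for $q+a>c$. Since $q\ge c-1$, only the case
$a=1$, $q=c-1$ is left. As $\ov\sC^1\cong\ov\sQ^0$, we have to show that
\[
\Omega^{d-1}_{k'/\Q}\otimes_{k'}(R^{c-1}\pi_*\ov\sQ^0)_y=0.
\]

If $c>t+1$, then $k'$ has transcendence degree $t+d-c<d-1$ over $\Q$, and the
first factor is zero.

Suppose $c\le t+1$. We have $R^c\pi_*\sO=0$, so the second factor is a quotient
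of $(R^{c-1}\pi_*\sO(-\wt D))_y\cong(R^{c-1}\pi_*\sO)_y$. By duality and the
Grauert-Riemenschneider vanishing theorem, the Matlis dual of this module is
$H^1_y(\pi_*\omega_{\wt X})$. By hypothesis, the latter is $H^1_y(\omega_X)$.
It vanishes because $\omega_X$ is reflexive and $c\ge2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:0}(1)}
Put $\sC_X=\sK^M_{d,(X,D)}/\sK^M_{d,(X,ND)}$. Pull-back gives a map from the
exact sequence
\[
H^{d-1}(X,\sC_X)\xrightarrow{\delta} C_{KS}(X,ND)\to C_{KS}(X,D)
\]
to the exact sequence
\[
H^{d-1}(\wt X,\sC)\xrightarrow{\delta} C_{KS}(\wt X,N\wt D)\to
C_{KS}(\wt X,\wt D),
\]
compatibly with the cycle class maps.

We claim that the map on the first terms is surjective. For $q\ge1$,
Proposition~\ref{prop:van} says that $R^q\pi_*\sC$ is supported in dimension
at most $d-q-2$. So $H^{d-1-q}(X,R^q\pi_*\sC)=0$, and
$H^{d-1}(X,\pi_*\sC)\to H^{d-1}(\wt X,\sC)$ is surjective by the Leray
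spectral sequence. The map $\sC_X\to\pi_*\sC$ is an isomorphism in codimension
at most one, so it is surjective on $H^{d-1}$. This proves the claim.

Now let $\zeta\in\sR_0(X|D)=\sR_0(\wt X|\wt D)$. It dies in
$C_{KS}(\wt X,\wt D)$ by Theorem~\ref{thm:Jac} for the smooth variety $\wt X$.
By the claim, its class in $C_{KS}(\wt X,N\wt D)$ is $\pi^*\delta(\xi)$ for
some $\xi\in H^{d-1}(X,\sC_X)$. Write $\delta(\xi)=\cyc_{X|ND}(\zeta')$ with
$\zeta'\in\sZ_0(U)$. Then $\zeta'$ dies in $C_{KS}(X,D)$, while $\zeta-\zeta'$
dies in $C_{KS}(\wt X,N\wt D)$.

By Proposition~\ref{prop:RS}, $\zeta-\zeta'$ lies in
$\sR_0(\wt X|N\wt D)=\sR_0(X|ND)$. It therefore dies in $C_{KS}(X,D)$, by
Theorem~\ref{thm:Jac} and the choice of $N$. Hence $\cyc_{X|D}(\zeta)=0$, and
Proposition~\ref{prop:RS} completes the proof. \qed

\section{Failure of Bloch's formula}\label{sec:fail}
In this section, we prove the remaining assertions. In each case, we construct
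a homomorphism on $C_{KS}(X,D)$ which is non-zero on a rational equivalence.

\subsection{Homomorphisms defined by forms}\label{sec:chi}
Let $D$ be a modulus and let $\alpha\in H^0(U,\Omega^j_U)$ satisfy
\begin{equation}\label{eq:adm}
f\alpha\text{ and }df\wedge\alpha\text{ are regular at the generic points of }D,
\end{equation}
where $f$ is a local equation of $D$. Let $L/k$ be any field extension. For a
section $\sigma$ of $\sF_{D_L}$, the form $\alpha\wedge\dlog\sigma$ on $X_L$ is
regular in codimension one. This follows from (K1) and the equality
\[
\alpha\wedge\dlog(1+fa)=(1+fa)^{-1}\alpha\wedge(f\,da+a\,df).
\]
We take its component in $\omega_X\otimes_k\Omega^j_L$ and apply the trace of
$X$. This gives a homomorphism
\[
\chi_\alpha\colon C_{KS}(X_L,D_L)\to
H^d(X,\omega_X)\otimes_k\Omega^j_L\to\Omega^j_L,
\]
which is natural in $L$. If $L/k$ is finitely generated of transcendence
degree $j$, then \eqref{eq:rec} and \eqref{eq:res} give
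\begin{equation}\label{eq:chi}
\chi_\alpha(\cyc(\nu_*\divf(g)))=
\sum_{P\in\nu^{-1}(D_L)}\pm\Res_P(\alpha\wedge\dlog g).
\end{equation}

\begin{prop}\label{prop:fail}
Suppose that $\alpha$ satisfies \eqref{eq:adm}, and that $f\alpha$ has a pole
along a prime divisor $E$ over $X$, where $f$ is an equation of $D$ at the
center of $E$. Then Bloch's formula fails for $(X_L,D_L)$ for every separable
extension $L$ of $k(T_1,\dots,T_j)$.
\end{prop}
\begin{proof}
We have $j\ge1$, and the center of $E$ lies in $X_\sing\subset D$. Let $E$ lie
on the normal model $X'$, and let $m\ge1$ be the order of the pole. Near a
general closed point $e\in E$, both $X'$ and $E=\{z=0\}$ are smooth,
$X'\setminus E$ is an open subset of $U$, and $z^mf\alpha$ is regular and
nowhere zero.

Extend $z$ to regular parameters $z,y_1,\dots,y_{d-1}$ at $e$. Since
$d-j\le d-1$, the forms $\bigwedge_{i\in I}d(y_i+\epsilon_iz)$, with $|I|=d-j$
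and $\epsilon_i\in\{0,1\}$, generate $\Omega^{d-j}_{X',e}$. After changing the
$y_i$ accordingly and renumbering, we can assume that
$z^mf\alpha\wedge dy_j\wedge\dots\wedge dy_{d-1}$ does not vanish at $e$. On
the smooth $j$-dimensional variety $W=\{y_j=\dots=y_{d-1}=0\}$ through $e$, we
then have
\[
f\alpha|_W=uz^{-m}\,dz\wedge dy_1\wedge\dots\wedge dy_{j-1}
\]
with $u$ a unit at $e$.

First let $L=k(y_1,\dots,y_{j-1},T)$, where $T$ is a new variable. Then
$k(W)(T)$ is the function field of a curve $C\subset X_L$ not contained in
$D_L$. The divisor $W\cap E$ defines a point $P\in C_n$ over $D_L$, whose
residue field $k(W\cap E)(T)$ is separable over $L$. Choose
$a\in\sO_{W,W\cap E}$ such that $(au)(P)$ has non-zero trace to $L$, and put
$g=1+Taz^{m-1}f$. Since $\alpha|_W$ has top degree on $W$, we have
\[
\alpha\wedge\dlog g=aug^{-1}\dlog z\wedge dy_1\wedge\dots\wedge dy_{j-1}
\wedge dT
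\]
on $C$. As $g(P)=1$, its residue at $P$ is non-zero.

By weak approximation, we replace $g$ by a function which is sufficiently
close to $g$ at $P$, and to $1$ at the other points over $D_L$. Then
$\zeta=\nu_*\divf(g)$ lies in $\sR_0(X_L|D_L)$, and
$\chi_\alpha(\cyc(\zeta))\ne0$ by \eqref{eq:chi}.

If $L'/L$ is separable, then $\zeta_{L'}\in\sR_0(X_{L'}|D_{L'})$ and
$\Omega^j_L\to\Omega^j_{L'}$ is injective. So $\cyc(\zeta_{L'})\neq0$ as well.
\end{proof}

{\bf Proof of Theorem~\ref{thm:p}(2).}
Suppose that $j$-forms do not extend for some $j\le r$. Let $D_1$ be any
modulus. Choose an ample modulus $H\ge D_1$ and let $D=pnH$, with $n$ so large
that $\Omega^{[j]}_X(D)$ is globally generated. The forms which extend make up
a proper $\sO_X$-submodule of $\Omega^{[j]}_X$. So there is a global section
$\alpha$ of $\Omega^{[j]}_X(D)$ such that $f\alpha$ has a pole along some
prime divisor over $X$. We can take $f$ to be a $p$-th power, so that
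\eqref{eq:adm} holds. By Proposition~\ref{prop:fail}, Bloch's formula fails
for $D$ over $k(T_1,\dots,T_r)$. \qed

\medskip
{\bf Proof of Theorem~\ref{thm:0}(2).}
Suppose $\pi_*\omega_{\wt X}\ne\omega_X$. As above, we find an arbitrarily
large modulus $D$ and a section $\alpha$ of $\omega_X(D)$ which is not a
section of $(\pi_*\omega_{\wt X})(D)$. Condition \eqref{eq:adm} holds because
$df\wedge\alpha=0$. The data $X,\pi,D,\alpha$ descend to a finitely generated
subfield $k_0$, and $k$ contains a copy of $k_0(T_1,\dots,T_d)$. We apply
Proposition~\ref{prop:fail} over $k_0$ with $L=k$. \qed

\medskip
{\bf Proof of Theorem~\ref{thm:0}(3).}
Put $d=t+1$. Let $B\subset\P^d_\Q$ be a smooth hypersurface of degree $d+1$ in
the coordinates $x_0,\dots,x_d$, and let $\beta$ be a non-zero regular
$t$-form on $B$. The projective cone $X\subset\P^{d+1}_\Q$ over $B$ is normal,
and it is smooth in codimension at most $t$.

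Let $D=\{x_0=0\}$, $w=x_{d+1}/x_0$ and $\alpha=w\beta$. At a generic point of
$D$, we can take $f=x_0/x_i$ for some $i\le d$. Then $f\alpha$ is regular and
$df\wedge\alpha=0$, so \eqref{eq:adm} holds.

The field $L=\Q(B)$ has transcendence degree $t$. The ruling over the generic
point of $B$ is a line in $X_L$ with coordinate $w$, and $D_L$ restricts to
$[\infty]$ on it. So $g=1-w^{-1}$ defines an element of $\sR_0(X_L|D_L)$.
Since $\Res_\infty(\alpha\wedge\dlog g)=\pm\beta\ne0$, the formula fails for
$(X_L,D_L)$ by \eqref{eq:chi}. \qed

\subsection{Proof of Theorem~\ref{thm:ex}}
We shall use the following form of the reciprocity map
\cite[Proposition~5.2, Theorem~5.7]{GK}. Let $\chi\in H^1_{\rm et}(U,\Q/\Z)$.
Suppose that at each generic point of $D$, of multiplicity $m$, it lies in the
$m$-th step of the Matsuda filtration. Then the evaluation of $\chi$ on
Frobenius elements factors through $C_{KS}(X,D)$.

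\medskip
(1) Let $x_0,x_1,y$ be the coordinates of $\P(1,1,p)$. Put $w=y/x_0^p$ and let
$D$ be the Cartier divisor of $x_0^p$, so that $U=\A^2$. Write $n=p^sn'$ with
$p\nmid n'$. Let $\chi$ be the Artin-Schreier-Witt character of the Witt
vector $(w^{n'},0,\dots,0)$ of length $s+1$.

Recall that if $p^{s+1}$ divides $m$, then the $m$-th step of the Matsuda
filtration, indexed as in \cite{GK}, contains the characters of all Witt
vectors $(a_s,\dots,a_0)$ with $p^iv(a_i)\ge-m$ for all $i$
\cite[\S~3]{Matsuda}. At the generic point of $D$, we have $v(w)=-p$, and $nD$
has multiplicity $m=pn$. So $\chi$ factors through $C_{KS}(X,nD)$.

The curve $C=\{x_1=0\}$ is a projective line with coordinate $w$, and
$D|_C=[\infty]$. On $C$, the character $\chi$ has Swan conductor $n$ at
$\infty$, and hence conductor $n+1$. By class field theory for $C$, it does
not kill $\sR_0(C|n[\infty])$. Therefore $\cyc_{X|nD}$ does not kill
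$\sR_0(X|nD)$.

\medskip
(2) Let $G=\Z/p$ and let $\rho\colon Z=(\P^1)^p\to X=Z/G$ be the quotient map.
It is \'etale away from the small diagonal, which has codimension $p-1\ge2$.
Hence $\Omega^{[j]}_X=(\rho_*\Omega^j_Z)^G$.

We first show that all forms extend. The sheaf $\Omega^j_Z$ is a sum of line
bundles indexed by the $j$-element subsets of $\Z/p$. For $0<j<p$, the group
$G$ permutes these subsets freely. So an invariant $j$-form is the trace of a
regular form $\beta$. Let $A$ be the local ring of a prime divisor over the
open set in question, and let $A'$ be its integral closure in $k(Z)$. Then
$\beta\in\Omega^j_{A'}$, and $A\to A'$ is a finite flat local complete
intersection. Hence $\Tr(\beta)\in\Omega^j_A$ by \cite[\S~16]{Kunz}.

For $j=p$, note that near its singular points, $X$ is the quotient of the
regular representation of $G$. The sheaf $\omega_X$ is generated there by the
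invariant volume form. By a theorem of Yasuda \cite{Yasuda}, the quotient of a
linear representation of $G$ with Jordan blocks of sizes $d_i$ has canonical
singularities if $\sum d_i(d_i-1)/2\ge p$. Here the sum is $p(p-1)/2\ge p$. So
$p$-forms extend too.

We now construct the modulus. Regard the points of $\P^1$ as linear forms in
$T_0,T_1$. Multiplication defines a finite map from $X$ to the projective
space of binary forms of degree $p$. Let $D$ be the pull-back of the
hyperplane on which the coefficient of $T_0T_1^{p-1}$ vanishes. This
hyperplane contains all $p$-th powers, so $D$ is a modulus.

The map $\P^1\to Z$ given by $z\mapsto((z+i)T_1-T_0)_{i\in\Z/p}$ is
equivariant for $z\mapsto z+1$. It induces a map $\nu\colon\P^1\to X$ from the
line with coordinate $a=z^p-z$. We have
\[
\prod_{i\in\Z/p}((z+i)T_1-T_0)=aT_1^p+T_0T_1^{p-1}-T_0^p .
\]
So $\nu$ is a closed immersion and $\nu^*D=[\infty]$. Choose $a_0\in k$ with
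non-zero trace to $\mathbb F_p$. Then
\[
\zeta=[\nu(a_0)]-[\nu(0)]=\nu_*\divf(1-a_0/a)\in\sR_0(X|D).
\]
The character $\chi$ of the covering $\rho$ is unramified at the generic
points of $D$, so it factors through $C_{KS}(X,D)$. Its pull-back under $\nu$
is the character of $z^p-z=a$. Hence
$\chi(\zeta)=\pm\Tr_{k/\mathbb F_p}(a_0)\ne0$, and Bloch's formula fails for
$(X,D)$. \qed

\begin{thebibliography}{99}

\bibitem{BKS} F. Binda, A. Krishna, S. Saito, \emph{Bloch's formula for
0-cycles with modulus and higher-dimensional class field theory},
J. Algebraic Geom. {\bf 32} (2023), 323--384.

\bibitem{BK} S. Bloch, K. Kato, \emph{$p$-adic \'etale cohomology},
Publ. Math. IH\'ES {\bf 63} (1986), 107--152.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models},
Springer, 1990.

\bibitem{GK20} R. Gupta, A. Krishna, \emph{$K$-theory and 0-cycles on
schemes}, J. Algebraic Geom. {\bf 29} (2020), 547--601.

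\bibitem{GK} R. Gupta, A. Krishna, \emph{Idele class groups with modulus},
Adv. Math. {\bf 404} (2022), 108376.

\bibitem{RD} R. Hartshorne, \emph{Residues and duality}, Lecture Notes in
Math. {\bf 20}, Springer, 1966.

\bibitem{KSY} B. Kahn, S. Saito, T. Yamazaki, \emph{Reciprocity sheaves, II},
Homology Homotopy Appl. {\bf 24} (2022), 71--91.

\bibitem{Kap} I. Kaplansky, \emph{Commutative rings}, revised edition,
University of Chicago Press, 1974.

\bibitem{Kato89} K. Kato, \emph{Swan conductors for characters of degree one
in the imperfect residue field case}, Contemp. Math. {\bf 83} (1989), 101--131.

\bibitem{KS} K. Kato, S. Saito, \emph{Global class field theory of arithmetic
schemes}, Contemp. Math. {\bf 55} (1986), 255--331.

\bibitem{KeSc} S. Kebekus, C. Schnell, \emph{Extending holomorphic forms from
the regular locus of a complex space to a resolution of singularities},
J. Amer. Math. Soc. {\bf 34} (2021), 315--368.

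\bibitem{Kerz09} M. Kerz, \emph{The Gersten conjecture for Milnor $K$-theory},
Invent. Math. {\bf 175} (2009), 1--33.

\bibitem{Kerz10} M. Kerz, \emph{Milnor $K$-theory of local rings with finite
residue fields}, J. Algebraic Geom. {\bf 19} (2010), 173--191.

\bibitem{KeS} M. Kerz, S. Saito, \emph{Chow group of 0-cycles with modulus and
higher-dimensional class field theory}, Duke Math. J. {\bf 165} (2016),
2811--2897.

\bibitem{KrSr} A. Krishna, V. Srinivas, \emph{Zero-cycles and $K$-theory on
normal surfaces}, Ann. of Math. {\bf 156} (2002), 155--195.

\bibitem{Kunz} E. Kunz, \emph{K\"ahler differentials}, Vieweg, 1986.

\bibitem{Matsuda} S. Matsuda, \emph{On the Swan conductor in positive
characteristic}, Amer. J. Math. {\bf 119} (1997), 705--739.

\bibitem{Mumford} D. Mumford, \emph{Rational equivalence of 0-cycles on
surfaces}, J. Math. Kyoto Univ. {\bf 9} (1969), 195--204.

\bibitem{MP} M. Musta\c{t}\u{a}, M. Popa, \emph{Hodge ideals},
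Mem. Amer. Math. Soc. {\bf 262} (2019), no.~1268; arXiv:1605.08088.

\bibitem{Rost} M. Rost, \emph{Chow groups with coefficients},
Doc. Math. {\bf 1} (1996), 319--393.

\bibitem{RS-cyc} K. R\"ulling, S. Saito, \emph{Cycle class maps for Chow
groups of zero-cycles with modulus}, J. Pure Appl. Algebra {\bf 227} (2023);
arXiv:2111.00214.

\bibitem{RS-1} K. R\"ulling, S. Saito, \emph{Ramification theory of
reciprocity sheaves, I: Zariski-Nagata purity}, J. reine angew. Math.
{\bf 797} (2023); arXiv:2111.01459.

\bibitem{RS-2} K. R\"ulling, S. Saito, \emph{Ramification theory of
reciprocity sheaves, II: Higher local symbols}, Eur. J. Math. {\bf 9} (2023);
arXiv:2111.13373.

\bibitem{Saito} S. Saito, \emph{Purity of reciprocity sheaves},
Adv. Math. {\bf 366} (2020), 107067.

\bibitem{Yasuda} T. Yasuda, \emph{Discrepancies of $p$-cyclic quotient
varieties}, J. Math. Sci. Univ. Tokyo {\bf 26} (2019), 1--14; arXiv:1710.06044.

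\end{thebibliography}
\end{document}
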